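\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\renewcommand{\thepart}{\Roman{part}}
\numberwithin{equation}{subsection}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
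\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Char}{char}

\title[Symbol length and Pfister numbers]{The growth of symbol length in Brauer groups, with an application to Pfister numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 16K50; Secondary: 11E81, 12G05, 14C25, 13A50}

\begin{document}

\begin{abstract}
We determine the asymptotic number of symbols needed to express a Brauer class of prime exponent $p$, up to field extensions of degree prime to $p$. In characteristic different from $p$, a class of index $p^j$ becomes a sum of at most $p^{j-1}+j$ symbols over such an extension. In every characteristic, there are classes of index $p^j$ which need at least $p^{j-1}$ symbols over every such extension. More generally, we exhibit cyclic algebras of prime power degree $n$ and exponent $e$ whose symbol length is exactly $n/e$. The method for the upper bound also gives an explicit exponential bound, up to extensions of odd degree, for the Pfister numbers of quadratic forms in $I^3$.
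\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over a field with enough roots of unity, every Brauer class is a sum of symbols \cite{MS}. The theorem does not say how many symbols are needed. The same question arises in higher Galois cohomology and in the Witt ring, and most of the known answers come from exceptional structures in low dimensions. Albert proved that a class of exponent $2$ and index $4$ is a sum of two symbols. In degree $3$, Rigby \cite{Rigby} uses bi-octonion algebras to recover Rost's description of the $14$-dimensional forms in $I^3$, whose Arason invariants have symbol length at most $3$. He points out that this is the end of the exceptional range, and that no upper bound is known for the Pfister number $\Pf(3,16)$. This paper is about what happens beyond that range.

The basic case is the \emph{symbol length problem} for the Brauer group \cite[\S3]{ABGV}: how many symbols of degree $p$ are needed for a class of exponent $p$ and index $p^j$? For index $8$ the answer is $4$, by Tignol \cite{Tig78} and Amitsur, Rowen, and Tignol \cite{ART}. In general the known bounds are very far apart. The lower bounds known to us are linear in $j$; they come from indecomposable algebras, such as those of Jacob \cite{Jacob} and Karpenko \cite{Kar95,Kar98}, or from valuation theory \cite{CM}. In characteristic $p$, Florence \cite{Florence} proved the upper bound $p^j-1$. For fields containing an algebraically closed field, Matzri \cite{Matzri} gave explicit upper bounds which are doubly exponential in $j$.

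For a class $\alpha$ of exponent $p$, let $\lambda(\alpha)$ be its symbol length, and let $\lambda_p(\alpha)$ be the minimum of $\lambda(\alpha_{F'})$ over the finite extensions $F'$ of degree prime to $p$. Our main result combines Theorems \ref{thm:lower} and \ref{thm:upper}.

\begin{theoremalpha}\label{A}
Let $p$ be a prime and let $j\ge1$.
\begin{enumerate}[\rm (1)]
\item If $\Char(F)\ne p$ and $\alpha\in\Br(F)$ has exponent $p$ and index $p^j$, then
\[\lambda_p(\alpha)\le p^{j-1}+j.\]
\item Every field has an extension $F$ with a class $\alpha\in\Br(F)$ of exponent $p$ and index $p^j$ such that
\[\lambda(\alpha)\ge\lambda_p(\alpha)\ge p^{j-1}.\]
\end{enumerate}
\end{theoremalpha}

Thus the largest value of $\lambda_p$ is asymptotic to $p^{j-1}$ in characteristic different from $p$. In characteristic $p$, part (2) shows that Florence's bound for $\lambda$ is optimal up to a factor of $p$. Two questions are left open: whether the term $j$ in (1) can be removed, and whether (1) holds without extending the field.

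The lower bound holds for all prime power exponents, and the examples are cyclic algebras. Tignol \cite{Tig83} showed that a cyclic algebra of degree $n$ and exponent $e$ is a sum of at most $n/e$ symbols of degree $e$, if the field contains a primitive $e$-th root of unity. We prove in Theorem \ref{thm:lower} that his bound is sharp.

\begin{theoremalpha}\label{B}
Let $1<e\le n$ be powers of $p$. Every field has an extension $F$ with a cyclic division algebra $A$ of degree $n$ and exponent $e$ with the following property. If $F'/F$ is finite of degree prime to $p$, and $A_{F'}$ is Brauer equivalent to $A_1\otimes\dots\otimes A_m$ for some central simple $F'$-algebras $A_i$, then
\[\sum_{i=1}^m(\deg A_i-1)\ge n-\frac ne.\]
In particular, at least $n/e$ symbols of degree $e$ are needed to express $A$.
\end{theoremalpha}

The last result returns to quadratic forms. Brosnan, Reichstein, and Vistoli \cite{BRV} proved that $\Pf(3,d)$ grows at least exponentially with $d$, and Karpenko \cite{Kar17} proved that $\Pf(3,16)\ge4$. Results for forms in $I^2$ and for rigid fields are in \cite{PST} and \cite{Lorenz}. In Theorem \ref{thm:pfister} we obtain an exponential upper bound, again after extending the field.

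\begin{theoremalpha}\label{C}
Let $\Char(F)\ne2$ and let $q$ be a form of dimension $2m+2$ in $I^3(F)$. Over some extension of odd degree, $q$ is Witt equivalent to a sum of at most $m\,2^{m+1}$ forms similar to $3$-Pfister forms. If $\dim q=16$, then $783$ such forms suffice.
\end{theoremalpha}

The two parts of the paper are independent. Part \ref{pt:lower} studies Euler characteristics of coherent sheaves on a Severi--Brauer variety. The use of the topological filtration on $K_0$ to obstruct decompositions of an algebra is due to Karpenko \cite{Kar95,Kar98}, and congruences for Euler characteristics are studied in \cite{ELW}. Part \ref{pt:upper} varies a presentation by symbols over a tower of projective bundles, an idea taken from Rost's chain lemma \cite{HW}. Its algebraic side uses divided difference operators for modular reflection groups, in the manner of Kac and Peterson \cite{KP}. Table \ref{table} collects the results.

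\part{Lower bounds}\label{pt:lower}

\section{Preliminaries}

\subsection{Symbols}
A \emph{symbol of degree $e$} is the class of a cyclic algebra of degree $e$. If $F$ contains a primitive $e$-th root of unity $\omega$, these are the classes of the algebras $(a,b)_e$ generated by $u,v$ with $u^e=a$, $v^e=b$, and $uv=\omega vu$. The symbol length of a class of exponent $e$ is the least number of symbols of degree $e$ whose sum is that class, or $\infty$ if there is no such sum. We refer to \cite{GS} for cyclic algebras and Severi--Brauer varieties.

\subsection{Euler characteristics}\label{sec:euler}
Let $X$ be a projective $F$-scheme. Write $G(X)$ for the Grothendieck group of coherent sheaves, and $G_d(X)$ for the subgroup generated by the sheaves whose support has dimension at most $d$. We use the following standard facts; see \cite[\S15.1]{Fulton}.
\begin{enumerate}[(i)]
\item The rule $[Y]\mapsto[\cO_Y]$ defines a surjection $\CH_d(X)\to G_d(X)/G_{d-1}(X)$.
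\item Proper push-forward preserves $G_d$ and the Euler characteristic $\chi$.
\item If $\cL$ is a line bundle, multiplication by $1-[\cL]$ maps $G_d(X)$ into $G_{d-1}(X)$.
\end{enumerate}
Euler characteristics are always computed with dimensions over $F$.

\section{Cyclic algebras of large symbol length}

\subsection{The algebra}\label{sec:algebra}
Let $1<e\le n$ be powers of $p$, and put $r=n/e$. Let $L/k$ be a cyclic field extension of degree $n$ with generator $\sigma$. Any field has an extension $k$ for which such an $L$ exists: let $\ZZ/n\ZZ$ permute $n$ variables cyclically. Let $L_1\subset L$ be the subfield of degree $r$ over $k$. Let $F$ be the function field of the torus $R_{L_1/k}(\Gm)$, let $z\in(L_1F)^\times$ be its generic point, and define
\[b=N_{L_1F/F}(z),\qquad A=(LF/F,\sigma,b).\]
The class $e[A]$ is that of $(L_1F/F,\sigma,b)$, which is trivial. The polynomial $b$ is irreducible, and the residue field of its divisor is purely transcendental over $L_1$. The residue of $A$ along this divisor is therefore a character of order $[L:L_1]=e$. So $A$ has exponent exactly $e$.

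For example, with $k=\mathbb{C}(t)$ we obtain $F=\mathbb{C}(t,z_0,\dots,z_{r-1})$ and
\[A=(t,b)_n,\qquad b=\prod_{\theta^r=t}(z_0+z_1\theta+\dots+z_{r-1}\theta^{r-1}).\]

\subsection{Its Severi--Brauer variety}
Let $X$ be the twist of $\PP^{n-1}_F$ by the cocycle that sends $\sigma$ to
\[(x_1:\dots:x_n)\longmapsto(x_2:\dots:x_n:bx_1).\]
This is the Severi--Brauer variety of $A$ or of its opposite, depending on conventions; the two have the same splitting fields. The cocycle permutes the coordinate hyperplanes transitively, so their union descends to a divisor $D\subset X$. On the complement, the functions
\[x_2/x_1,\quad\dots,\quad x_n/x_{n-1},\quad bx_1/x_n\]
are permuted cyclically and have product $b$. They identify $X\setminus D$ with the $F$-variety of elements $y\in R_{L/k}(\Gm)$ satisfying $N_{L/k}(y)=b$.

\begin{lemma}\label{lem:chow}
$\CH^c(X\setminus D)=0$ for all $c\ge r$.
\end{lemma}

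\begin{proof}
The variety $X\setminus D$ is the generic fibre of the second projection of
\[T=\{(y,z)\in R_{L/k}(\Gm)\times R_{L_1/k}(\Gm)\mid N_{L/k}(y)=N_{L_1/k}(z)\}.\]
The substitution $w=z/N_{L/L_1}(y)$ identifies $T$ with the product of $R_{L/k}(\Gm)$ and the norm-one torus of $L_1/k$. Since $L_1/k$ is cyclic, the latter torus is isomorphic to $R_{L_1/k}(\Gm)/\Gm$. Hence $T$ is open in $\mathbb{A}^n\times\PP^{r-1}$, and $\CH^c(T)=0$ for $c\ge r$. Restriction to the generic fibre is surjective on Chow groups.
\end{proof}

\begin{proposition}\label{prop:chi}
If $d<n-r$, then $\chi$ is divisible by $p$ on $G_d(X)$.
\end{proposition}

\begin{proof}
We use induction on $d$, starting from $G_{-1}(X)=0$. Since $\dim X-d\ge r$, Lemma \ref{lem:chow} shows that $\CH_d(X)$ is generated by integral subvarieties $Y\subset D$. By \ref{sec:euler}~(i) and induction, it is enough to show that $p$ divides $\chi(\cO_Y)$ for these $Y$.

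The scheme $Y_{LF}$ is reducible. Otherwise it would lie in one coordinate hyperplane, hence in all of them by Galois conjugation, and their intersection is empty. As $LF/F$ is Galois, the function field of $Y$ contains a nontrivial subextension $E$ of $LF/F$. The normalisation $\tilde Y$ is then a scheme over $E$, so $\chi(\cO_{\tilde Y})$ is divisible by $[E:F]$, and hence by $p$. Finally, the push-forward of $[\cO_{\tilde Y}]$ differs from $[\cO_Y]$ by an element of $G_{d-1}(X)$.
\end{proof}

\begin{corollary}\label{cor:splitting}
Let $Z$ be a regular integral projective $F$-scheme whose function field splits $A$. If $\chi(\cO_Z)$ is prime to $p$, then $\dim Z\ge n-r$.
\end{corollary}

\begin{proof}
The Brauer group of $Z$ injects into that of its function field. So $\pi:X\times_FZ\to Z$ is the projective bundle of a vector bundle of rank $n$. By \ref{sec:euler}~(iii), the class
\[\gamma=(1-[\cO(-1)])^{n-1}\]
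lies in $G_{\dim Z}(X\times_FZ)$. We have $R\pi_*\cO(-i)=0$ for $0<i<n$, and therefore $\pi_*\gamma=[\cO_Z]$. The push-forward of $\gamma$ to $X$ is thus an element of $G_{\dim Z}(X)$ with Euler characteristic $\chi(\cO_Z)$. Now apply Proposition \ref{prop:chi}.
\end{proof}

\begin{theorem}\label{thm:lower}
The algebra $A$ of \ref{sec:algebra} is a division algebra with the property stated in Theorem \ref{B}. If $k$ contains a primitive $e$-th root of unity, the symbol length of $A$ is exactly $n/e$.
\end{theorem}

\begin{proof}
Suppose $A_{F'}$ is Brauer equivalent to $A_1\otimes\dots\otimes A_m$. Let $Z$ be the product over $F'$ of the Severi--Brauer varieties of the $A_i$, viewed as an $F$-scheme. Its function field splits $A$, and $\chi(\cO_Z)=[F':F]$ is prime to $p$. Corollary \ref{cor:splitting} gives
\[\sum_i(\deg A_i-1)=\dim Z\ge n-r=r(e-1).\]
If every $A_i$ has degree $e$, then $m\ge r$. Taking $m=1$ instead, we see that the index of $A$ exceeds $n-r\ge n/p$, so it equals $n$.

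For the last statement we recall the upper bound of \cite{Tig83}. By the projection formula, $[A]$ is the corestriction from $L_1F$ of the symbol $(LF/L_1F,\sigma^r,z)$ of degree $e$. By \cite{RT}, the corestriction of a symbol along an extension of degree $r$ is a sum of at most $r$ symbols.
\end{proof}

The case $e=p$ is Theorem \ref{A}~(2).

\part{Upper bounds}\label{pt:upper}

The argument for the upper bound goes as follows. A presentation of an algebra as a product of $m$ symbols can be changed by elementary moves, and successive moves are parameterised by a tower of projective bundles. If the presentation cannot be shortened, certain Chern classes vanish on every tower, and a smaller index forces more of them to vanish. The polynomials that vanish on all towers form an ideal $J$ which depends only on $p$ and $m$. We compare $J$ with the ideal of Dickson invariants and find a contradiction when $m$ is large.

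\section{Frames and towers}

In this section $F$ contains a primitive $p$-th root of unity $\omega$, and $A$ is a central simple $F$-algebra of degree $p^m$ and index $n$. We fix an $\FF_p$-vector space $V$ of dimension $2m$ with a nondegenerate alternating form $\langle\ ,\ \rangle$. We write $\Ch$ for the Chow ring modulo $p$.

\subsection{Frames}\label{sec:frames}
A \emph{frame} of $A$ is a family of lines $L_x=Fu_x\subset A$, indexed by $x\in V$, with $u_x\in A^\times$ and
\[L_0=F,\qquad L_xL_y=L_{x+y},\qquad u_xu_y=\omega^{\langle x,y\rangle}u_yu_x.\]
The $L_x$ are linearly independent, because conjugation by the $u_y$ acts on them through distinct characters. The monomials in the standard generators of a product of $m$ symbol algebras form a frame. Conversely, a frame and a symplectic basis $(e_i,f_i)$ of $V$ give a decomposition
\[A\simeq\bigotimes_{i=1}^m(u_{e_i}^p,u_{f_i}^p)_p.\]

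\begin{definition*}
A frame is \emph{degenerate} if $u_x^p\in F^{\times p}$ for some $x\ne0$.
\end{definition*}

Every nonzero vector belongs to a symplectic basis. So if $A$ has a degenerate frame, then $\lambda(A)<m$. If a frame is nondegenerate and $\Lambda\subset V$ is a totally isotropic subspace, then $\bigoplus_{x\in\Lambda}L_x$ is a field, by Kummer theory.

\subsection{Moves}\label{sec:moves}
Fix a frame and a nonzero $v\in V$. Let $K=\bigoplus_{i\in\FF_p}L_{iv}$, and let $\sigma$ be the automorphism of $K$ acting on $L_{iv}$ by $\omega^{-i}$. For $x\in V$, let $c(x)\in\{0,\dots,p-1\}$ represent $\langle v,x\rangle$. Conjugation by $u_x$ induces $\sigma^{c(x)}$ on $K$. Given $z\in K^\times$, put
\[z_c=z\,\sigma(z)\cdots\sigma^{c-1}(z),\qquad L'_x=z_{c(x)}L_x.\]
We have $z_p\in F^\times$ and $z_{c+p}=z_pz_c$, and also
\[(z_{c(x)}u_x)(z_{c(y)}u_y)=z_{c(x)+c(y)}u_xu_y.\]
Therefore $(L'_x)$ is a frame. We say it is obtained by a \emph{move} along $v$. For biquaternion algebras, chains of elementary changes of this kind were studied by Sivatski \cite{Sivatski}.

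\subsection{Towers}\label{sec:towers}
Fix an initial frame. To a sequence $(v_1,\dots,v_s)$ of nonzero vectors we attach a smooth projective $F$-variety $W$, called a \emph{tower with $s$ steps}, together with line bundles $\cL_x$ and maps $\varphi_x:\cL_x\to A\otimes\cO_W$ for $x\in V$. For $s=0$, take $W=\operatorname{Spec}F$ and $\cL_x=L_x$.

To add a step along $v$, let $W'\to W$ be the bundle of lines in $\mathcal{K}=\bigoplus_{i\in\FF_p}\cL_{iv}$. Let $\sigma$ act on the summand $\cL_{iv}$ by $\omega^{-i}$. Omitting pull-backs, define $\zeta_i$ to be the composition
\[\cO(-1)\hookrightarrow\mathcal{K}\xrightarrow{\ \sigma^i\ }\mathcal{K}\xrightarrow{\ \varphi\ }A\otimes\cO_{W'}.\]
Using the multiplication in $A$, set
\[\cL'_x=\cO(-1)^{\otimes c(x)}\otimes\cL_x,\qquad\varphi'_x=\zeta_0\zeta_1\cdots\zeta_{c(x)-1}\varphi_x.\]
Suppose the images of the $\varphi_x$ at a point $w\in W(F)$ form a nondegenerate frame. Then the corresponding $K$ is a field. An $F$-point of $W'$ over $w$ is a line $Fz\subset K$, and the $\varphi'_x$ at this point give the frame obtained by the move defined by $z$. By induction we have the following.

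\begin{lemma}\label{lem:points}
Suppose every frame obtained from the initial one by at most $s$ moves is nondegenerate. Then at each $F$-point of a tower with at most $s$ steps, the images of the $\varphi_x$ form a nondegenerate frame. \qed
\end{lemma}

\subsection{The ideal $J$}\label{sec:J}
Put $\ell(x)=c_1(\cL_x)\in\Ch^1(W)$. For a step along $v$, with $y=c_1(\cO(-1))$, we have
\begin{equation}\label{eq:step}
\ell'(x)=\ell(x)+\langle v,x\rangle y,\qquad \Ch(W')=\Ch(W)[y]/(y^p-\ell(v)^{p-1}y).
\end{equation}
Indeed, the first formula shows by induction that $\ell$ is linear, and the second is then the projective bundle formula. So $\ell$ extends to a graded homomorphism from $R=\Sym(V)$ to $\Ch(W)$. Define
\[J=\bigcap_W\ker\big(\ell:R\to\Ch(W)\big),\]
where $W$ ranges over all towers. This is a proper homogeneous ideal. By \eqref{eq:step}, it does not depend on $F$, on $A$, or on the initial frame.

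For $v\ne0$, let $T_v$ be the symplectic transvection $x\mapsto x+\langle v,x\rangle v$, extended to an automorphism of $R$.

\begin{lemma}\label{lem:Jstable}
\begin{enumerate}[\rm (i)]
\item[]
\item $(T_v-1)J\subset vJ$ for all $v\ne0$. In particular, $T_vJ\subset J$.
\item If $f\notin J$ is homogeneous of degree $d$, then $\ell(f)\ne0$ on some tower with at most $d$ steps.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $f\in J$. Apply the substitution $x\mapsto x+\langle v,x\rangle Y$ to $f$, and let $\sum_{i<p}f_iY^i$ be the remainder of the result modulo $Y^p-v^{p-1}Y$. For any tower $W$, adding a step along $v$ gives $\sum_i\ell(f_i)y^i=0$ in $\Ch(W')$. Thus $\ell(f_i)=0$ in $\Ch(W)$, and so $f_i\in J$. Setting $Y=0$ and $Y=v$ gives $f=f_0$ and $T_vf=\sum_if_iv^i$. This proves (i).

(ii) Let $y_1,\dots,y_s$ be the classes introduced by the steps of a tower on which $\ell(f)\neq0$. The monomials in the $y_i$ with exponents less than $p$ form a basis of its Chow ring. Choose one that occurs in $\ell(f)$. It involves at most $d$ of the $y_i$. By \eqref{eq:step}, setting the others equal to zero gives a homomorphism, compatible with $\ell$, onto the Chow ring of the tower formed from the remaining steps. The chosen monomial still occurs in the image of $\ell(f)$.
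\end{proof}

\subsection{The relations imposed by the index}
A field is \emph{$p$-special} if all of its finite extensions have $p$-power degree. Every field has a $p$-special algebraic extension whose finite subextensions have degree prime to $p$ \cite[Proposition~101.16]{EKM}. Passing to it does not change the index of a class of exponent $p$.

For a subset $\Sigma\subset V$, define homogeneous polynomials $h_d(\Sigma)\in R$ of degree $d$ by
\[\prod_{x\in\Sigma}(1+x)^{-1}=\sum_{d\ge0}h_d(\Sigma).\]

\begin{proposition}\label{prop:vanishing}
Let $F$ be $p$-special, and let $W$ be a tower at each of whose $F$-points the $\varphi_x$ give a nondegenerate frame. If $\Sigma$ is contained in a totally isotropic subspace of $V$, then
\[\ell(h_d(\Sigma))=0\qquad\text{for all }d>np^m-|\Sigma|.\]
\end{proposition}

\begin{proof}
A simple left $A$-module $M$ has dimension $np^m$ over $F$. Fix a nonzero $\xi\in M$. Acting on $\xi$ defines a map of vector bundles
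\[\mathcal{E}=\bigoplus_{x\in\Sigma}\cL_x\longrightarrow M\otimes\cO_W.\]
At an $F$-point, the fibre of $\mathcal{E}$ embeds in a subfield of $A$, by \ref{sec:frames}. So the map is injective there. Hence the closed set $Z$ where it fails to be injective has no $F$-points. Since $F$ is $p$-special, every closed point of $Z$ has degree divisible by $p$.

On $W\setminus Z$ the cokernel is a vector bundle of rank $np^m-|\Sigma|$ with total Chern class $c(\mathcal{E})^{-1}$. For $d$ greater than this rank, $\ell(h_d(\Sigma))$ therefore vanishes on $W\setminus Z$, so it is supported on $Z$. Its product with any class of complementary codimension has degree $0$ modulo $p$. The intersection pairing on $\Ch(W)$ is perfect, because $W$ is an iterated projective bundle over $F$. Thus $\ell(h_d(\Sigma))=0$.
\end{proof}

\section{Comparison with the Dickson invariants}

\subsection{Dickson invariants}\label{sec:dickson}
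Let $U$ be an $m$-dimensional $\FF_p$-vector space and let $S=\Sym(U)$. Define $\kappa_i\in S$, of degree $p^m-p^i$, by
\[\prod_{x\in U}(X+x)=X^{p^m}+\sum_{i=0}^{m-1}\kappa_iX^{p^i}.\]
By Dickson's theorem \cite{Dickson,Wilkerson}, the $\kappa_i$ generate the ring of invariants of $\GL(U)$, and they form a regular sequence in $S$. Let $\fd=(\kappa_0,\dots,\kappa_{m-1})$.

For an ideal $\mathfrak{a}\subset S$, let $\mathfrak{a}^{[p]}$ be the ideal generated by the $p$-th powers of its elements. Since $S$ is free over its subring of $p$-th powers,
\begin{equation}\label{eq:frob}
g^p\in\mathfrak{a}^{[p]}\iff g\in\mathfrak{a}.
\end{equation}

A \emph{reflection} is an element $\tau\in\GL(U)$ such that the image of $\tau-1$ is a line $\FF_px$. This includes transvections, and the reflections generate $\GL(U)$. The operator $\Delta_\tau=(\tau-1)/x$ on $S$ has degree $-1$ and satisfies
\[\Delta_\tau(fg)=\Delta_\tau(f)\tau(g)+f\Delta_\tau(g).\]
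Call a homogeneous ideal \emph{stable} if it is preserved by every $\Delta_\tau$. For example, $\fd$ is stable. The largest proper stable ideal is the ideal of generalised invariants of Kac and Peterson \cite{KP}. We include a proof of the fact we need about it.

\begin{lemma}\label{lem:KP}
Every proper stable ideal of $S$ is contained in $\fd$.
\end{lemma}

\begin{proof}
The sum $\fc$ of all proper stable ideals is proper and stable, and it contains $\fd$. A nonzero homogeneous element of least degree in $\fc$ is killed by every $\Delta_\tau$, so it is invariant under $\GL(U)$. Thus $\fc$ vanishes in degrees less than $d_0=p^m-p^{m-1}$.

Choose a maximal chain of stable ideals from $\fd$ to $S$. Let $I'\subset I$ be consecutive terms, and let $g\in I\setminus I'$ be homogeneous of least degree. Then $\Delta_\tau(g)\in I'$, and so
\[\Delta_\tau(fg)\equiv\Delta_\tau(f)g\pmod{I'}\qquad\text{for all }f\in S.\]
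It follows that $I'+Sg$, $I'+\fc g$, and $(I':g)$ are stable. By maximality of the chain, $I'+Sg=I$ and $I'+\fc g=I'$. So $(I':g)$ is a proper stable ideal containing $\fc$, and it equals $\fc$. Therefore $I/I'$ is a copy of $S/\fc$ with shifted grading.

For the Hilbert series this gives
\[P(t)\,H_{S/\fc}(t)=H_{S/\fd}(t)=\prod_{i=0}^{m-1}\frac{1-t^{p^m-p^i}}{1-t}\]
with $P\in\ZZ[t]$ and $P(1)>0$. Both ideals vanish in degrees less than $d_0$, so $P\equiv1$ modulo $t^{d_0}$. The roots of $P$ are roots of unity of order less than $p^m$, so we can write
\[P(t)=\prod_{d<p^m}(1-t^d)^{a_d},\qquad a_d\in\ZZ.\]
The congruence forces $a_d=0$ for $d<d_0$. If $d\ge d_0$ then $2d\ge p^m$, so $a_d$ is the multiplicity of a primitive $d$-th root of unity as a root of $P$. In particular $a_d\ge0$. But $\sum_da_d=0$ because $P(1)\ne0$. Hence $P=1$ and $\fc=\fd$.
\end{proof}

\subsection{Restriction to a Lagrangian}\label{sec:rho}
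Fix a maximal totally isotropic subspace $\Lambda_0\subset V$. From now on let $U=V/\Lambda_0$, and let $\rho:R\to S$ be the induced surjection. Every linear form on $U$ is $\langle e,-\rangle$ for a unique $e\in\Lambda_0$.

\begin{proposition}\label{prop:key}
$\rho(J)\subset\fd^{[p]}$.
\end{proposition}

\begin{proof}
Write $\bar J=\rho(J)$, which is a proper homogeneous ideal of $S$.

Let $e\in\Lambda_0$ be nonzero. Since $\rho T_e=\rho$, the map $f\mapsto\rho((T_ef-f)/e)$ is a derivation from $R$ to $S$. On $V$ it is $\langle e,-\rangle$. So it equals $\partial_e\circ\rho$, where $\partial_e$ is the derivation of $S$ extending this linear form. By Lemma \ref{lem:Jstable}~(i), $\bar J$ is preserved by all partial derivatives.

Choose a basis of $U$, and write an element of $\bar J$ as $\sum_\beta g_\beta^px^\beta$, where the monomials $x^\beta$ have exponents less than $p$. Differentiating, and starting with the largest $\beta$, shows that every $g_\beta^p$ lies in $\bar J$. Thus
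\[\bar J=\mathfrak{a}^{[p]},\qquad\text{where }\mathfrak{a}=\{g\in S\mid g^p\in\bar J\}.\]
By Lemma \ref{lem:KP}, it remains to show that $\mathfrak{a}$ is stable.

A reflection of $U$ has the form $\tau(u)=u+\langle e,u\rangle\rho(x)$, with $e\in\Lambda_0$ nonzero and $x\in V\setminus\Lambda_0$. We claim that $\tau$ is induced by an automorphism $\gamma$ of $V$ which preserves $\Lambda_0$ and is a product of transvections $T_v$ with $v$ in the span of $e$ and $x$.

If $\langle e,x\rangle=0$, take $\gamma=T_{x+e}T_x^{p-1}T_e^{p-1}$. This is the map
\[u\longmapsto u+\langle e,u\rangle x+\langle x,u\rangle e,\]
which has the required properties. If $\langle e,x\rangle\ne0$, then $e$ and $x$ span a hyperbolic plane, and $T_e$ and $T_x$ generate its group $\SL_2(\FF_p)$. Let $a=1+\langle e,x\rangle$, which is nonzero because $\tau$ is invertible. Take for $\gamma$ the map that sends $x$ to $ax$ and $e$ to $a^{-1}e$, and fixes the orthogonal complement of the plane. This proves the claim.

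Write $\gamma=T_{v_1}\cdots T_{v_s}$ accordingly. For $f\in J$, Lemma \ref{lem:Jstable}~(i) gives
\[\gamma f-f=\sum_i(T_{v_i}-1)T_{v_{i+1}}\cdots T_{v_s}f\ \in\ \sum_iv_iJ.\]
Each $\rho(v_i)$ is a multiple of $\rho(x)$. Applying $\rho$, we find that $\Delta_\tau(\bar J)\subset\bar J$. Now if $g\in\mathfrak{a}$, then
\[\rho(x)^{p-1}\Delta_\tau(g)^p=\Delta_\tau(g^p)\in\bar J.\]
Differentiating $p-1$ times with respect to $\rho(x)$ shows that $\Delta_\tau(g)^p\in\bar J$. So $\Delta_\tau(g)\in\mathfrak{a}$.
\end{proof}

\begin{lemma}\label{lem:euler}
Let $H\subset U$ be a subspace of dimension $r$, and let $E=\prod_{x\in U\setminus H}x$. Then $E^r\notin\fd$.
\end{lemma}

\begin{proof}
We use induction on $r$, for all $U$ at once. The case $r=0$ is clear. Suppose that $r\ge1$ and $E^r\in\fd$, and choose a nonzero $x\in H$. Since $\kappa_0$ is the product of all nonzero elements of $U$, the polynomial $E$ divides $\kappa_0/x$. Hence $(\kappa_0/x)E^{r-1}\in\fd$, which means that
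\[(\kappa_0/x)(E^{r-1}-xg)\in(\kappa_1,\dots,\kappa_{m-1})\]
for some $g\in S$. The element $\kappa_0$ is not a zero divisor modulo this ideal, so neither is $\kappa_0/x$. Therefore $E^{r-1}\in(x,\kappa_1,\dots,\kappa_{m-1})$.

Use primes for the objects attached to $H/\FF_px\subset U/\FF_px$. Reduction modulo $x$ sends $E$ to $(E')^p$, and it sends $\kappa_i$ to $(\kappa'_{i-1})^p$ for $i\ge1$. By \eqref{eq:frob} we get $(E')^{r-1}\in\fd'$, contrary to the induction hypothesis.
\end{proof}

\section{Shortening a sum of symbols}

\begin{theorem}\label{thm:upper}
Let $\Char(F)\ne p$, and let $\alpha\in\Br(F)$ have exponent $p$ and index $n=p^j$. Then $\lambda_p(\alpha)\le p^{j-1}+j$.
\end{theorem}

\begin{proof}
We may assume that $F$ is $p$-special, because a presentation by symbols involves only finitely many elements of the field. Then $F$ contains a primitive $p$-th root of unity, and $m=\lambda(\alpha)$ is finite by \cite{MS}. Let $A$ be a product of $m$ symbol algebras representing $\alpha$. It has a frame, and by minimality of $m$ none of its frames is degenerate. So Lemma \ref{lem:points} and Proposition \ref{prop:vanishing} apply to every tower. Consequently
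\[h_d(\Sigma)\in J\qquad\text{for all }d>np^m-|\Sigma|,\]
whenever $\Sigma$ lies in a totally isotropic subspace.

Put $r=n/p$, and suppose for a contradiction that $m\ge r+j+1$. Choose a symplectic basis $(e_i,f_i)$ of $V$ such that the $e_i$ span $\Lambda_0$. Define
\[\Lambda=\operatorname{span}(f_1,\dots,f_r,e_{r+1},\dots,e_{r+j}),\qquad\Sigma=\Lambda\cup\{e_{r+j+1}\}.\]
Then $\Sigma$ spans a totally isotropic subspace, and $|\Sigma|=np^r+1$. It follows that $h_d(\Sigma)\in J$ for $d=n(p^m-p^r)$.

The map $\rho$ kills $e_{r+j+1}$, and it sends $\Lambda$ onto an $r$-dimensional subspace $H\subset U$ with fibres of size $n$. Also, $\prod_{x\in U}(1+x)\equiv1$ modulo $\fd$, so the $n$-th power of this product is $1$ modulo $\fd^{[p]}$. Therefore
\[\sum_i\rho(h_i(\Sigma))=\prod_{x\in H}(1+x)^{-n}\equiv\prod_{x\in U\setminus H}(1+x)^n\pmod{\fd^{[p]}}.\]
The component of degree $d$ on the right is $E^n=(E^r)^p$, in the notation of Lemma \ref{lem:euler}. By that lemma and \eqref{eq:frob}, it does not lie in $\fd^{[p]}$. This contradicts Proposition \ref{prop:key}.
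\end{proof}

This completes the proof of Theorem \ref{A}.

\section{Quadratic forms}

In this section $p=2$ and $\Char(F)\ne2$. A Brauer class is a sum of $m$ quaternion classes if and only if it is the Clifford invariant of a form of dimension $2m+2$ in $I^2(F)$. Theorem \ref{A} therefore describes how large a substitute for the $6$-dimensional Albert form must be when the index exceeds $4$.

\begin{corollary}
Every class of exponent $2$ and index $2^j$ becomes, over an extension of odd degree, the Clifford invariant of a form in $I^2$ of dimension at most $2^j+2j+2$. For some such classes, every form in $I^2$ with that invariant has dimension at least $2^j+2$, over every extension of odd degree. \qed
\end{corollary}

\subsection{The frame of a form in $I^3$}\label{sec:formframe}
Let $q=\langle1,-a_1,\dots,-a_{2m+1}\rangle$ be in $I^3(F)$. Each component $A$ of its even Clifford algebra is split of degree $2^m$. It is generated by anticommuting elements $\gamma_i$ with $\gamma_i^2=a_i$, whose product is a scalar.

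Let $V=\FF_2^{2m+1}/\FF_2(1,\dots,1)$. Let $v_i$ be the images of the standard basis vectors, and set $\langle v_i,v_k\rangle=1$ for $i\ne k$. This defines a nondegenerate alternating form. The monomials in the $\gamma_i$ give a frame of $A$ with $L_{v_i}=F\gamma_i$. To any frame $\mathbf{L}$ of $A$ we attach the form
\[q_{\mathbf{L}}=\langle1,-u_{v_1}^2,\dots,-u_{v_{2m+1}}^2\rangle.\]
For the initial frame this is $q$.

\begin{lemma}\label{lem:move-form}
A move changes the Witt class of $q_{\mathbf{L}}$ by a sum of at most $m-1$ forms similar to $3$-Pfister forms.
\end{lemma}

\begin{proof}
Suppose the move is along $v$ and is defined by $z$. We can write $v=\sum_{i\in I}v_i$ with $|I|$ even, and then $\langle v,v_i\rangle=1$ if and only if $i\in I$. Let $q_I$ be the subform with entries $-u_{v_i}^2$ for $i\in I$. The move multiplies $q_I$ by $\nu=z\sigma(z)$ and does not change the other entries. So the Witt class changes by $\langle\nu,-1\rangle q_I$.

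The signed discriminant of $q_I$ is $u_v^2$, and $\nu$ is a norm from $F[u_v]$. By repeated use of the identity $\langle a,b,c\rangle=\langle a,b,c,abc\rangle-\langle abc\rangle$, the Witt class of $q_I$ is the sum of a binary form with the same signed discriminant and $|I|/2-1$ forms similar to $2$-Pfister forms. The binary form is annihilated by $\langle\nu,-1\rangle$, and $|I|\le2m$.
\end{proof}

\begin{theorem}\label{thm:pfister}
Let $F$ be $2$-special, and let $q\in I^3(F)$ have dimension $2m+2$, with $m\ge2$. Then $q$ is Witt equivalent to the sum of a form of dimension $2m$ in $I^3(F)$ and at most $(m-1)(2^m+2)$ forms similar to $3$-Pfister forms. Consequently, Theorem \ref{C} holds.
\end{theorem}

\begin{proof}
After scaling $q$ we are in the situation of \ref{sec:formframe}, and $A$ has index $n=1$. Choose $x\in V\setminus\Lambda_0$. The component of $\fd$ of degree $2^{m-1}$ is spanned by the invariant $\kappa_{m-1}$. As $m\ge2$, it does not contain $\rho(x)^{2^{m-1}}$. So $x^{2^m}\notin J$, by \eqref{eq:frob} and Proposition \ref{prop:key}. By Lemma \ref{lem:Jstable}~(ii), there is a tower with at most $2^m$ steps on which $\ell(x)^{2^m}\ne0$. Now Lemma \ref{lem:points} and Proposition \ref{prop:vanishing}, applied with $\Sigma=\{x\}$, show that a degenerate frame is reached after at most $2^m$ moves.

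In this frame, $u_w^2$ is a square for some $w\ne0$. The move along $v$ defined by $z=u_v$ replaces each $L_y$ by $L_{T_vy}$. Any two nonzero vectors of $V$ are related by a product of at most two transvections. So after at most two further moves, $u_{v_1}^2$ is a square and $q_{\mathbf{L}}$ is isotropic. Lemma \ref{lem:move-form} gives the first statement.

For Theorem \ref{C}, pass to a $2$-special extension and iterate. Forms of dimension at most $4$ in $I^3$ are hyperbolic, so the number of summands is at most
\[\sum_{i=2}^m(i-1)(2^i+2)=(m-2)2^{m+1}+4+m(m-1)\le m\,2^{m+1}.\]
If $\dim q=16$, we can stop after one step, since a $14$-dimensional form in $I^3$ needs at most three summands \cite[Proposition~2.3]{HT}. This gives $6\cdot130+3=783$. The resulting identity in the Witt ring is defined over a finite extension of odd degree.
\end{proof}

\subsection{Summary of the bounds}
Table \ref{table} lists bounds for the largest possible symbol length in each class of algebras. In the first row the lower bound is the true value for $j=1$, and also for index $4$ and index $8$. For index $16$ and exponent $2$, the true value lies between $8$ and $12$.

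\begin{table}[hbt]
\begin{center}{\scriptsize
\begin{tabular}{l|l|c|c|l}
Algebras & Field & Lower bound & Upper bound & References\\ \hline
&&&&\\
Index $p^j$, exponent $p$ & $p$-special, $\Char\ne p$ & $p^{j-1}$ & $p^{j-1}+j$ & \ref{thm:lower}, \ref{thm:upper}\\
&&&&\\
Index $n$, exponent $e$ & $\Char=p$ & $n/e$ & $n-1$ & \ref{thm:lower}, \cite{Florence}\\
&&&&\\
Cyclic of degree $n$, exponent $e$ & with a primitive $e$-th root of $1$ & $n/e$ & $n/e$ & \ref{thm:lower}, \cite{Tig83}\\
\end{tabular}}
\end{center}
\caption{Bounds for the maximal symbol length. Here $1<e\le n$ are powers of $p$.}\label{table}
\end{table}

\end{document}
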